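\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\title[Semi-stable MMP in polynomially many steps]{Semi-stable minimal model program in polynomially many steps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Exc}{\operatorname{Exc}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\ddiv}{\operatorname{div}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem*{notation}{Notation}
\newtheorem{say}[thm]{}
\newtheorem{step}{Step}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
Fujino proved that a dlt degeneration of log Calabi--Yau pairs over a curve reaches a minimal model after finitely many flips and divisorial contractions. We prove that polynomially many steps suffice in every fixed dimension. For a semi-stable degeneration, the bound is a polynomial in the degree of a fiber. The method also gives a minimal model program of polynomial length for every smooth projective variety of general type.
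\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec1}

The purpose of this paper is to bound the length of the semi-stable minimal model program constructed by Fujino in \cite{fujino}. Our tool is a quantitative termination criterion, Theorem \ref{poly}. It yields the following refinement of \cite[Theorems 1.1, 1.2, and 1.5]{fujino}.

\begin{thm}[Semi-stable minimal model program of polynomial length]\label{semi}
For every $n\geq 2$ there is a constant $c=c(n)$ with the following property. Let $X$ be a smooth quasi-projective $n$-fold, $Y$ a smooth curve, and $f:X\to Y$ a projective surjective morphism with connected fibers. Suppose that $f$ is smooth outside the fiber over a point $P$, that $\Supp f^*P$ has simple normal crossings, and that $IK_F\sim 0$ for a general fiber $F$ and a positive integer $I$. Let $A_1,\dots,A_\rho$ be $f$-very ample divisors which span $N^1(X/Y)$, and put
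$$
d=(A_1+\cdots+A_\rho)^{n-1}\cdot F.
$$
Then there is a sequence of flips and divisorial contractions
$$
X=X_0\dashrightarrow X_1\dashrightarrow\cdots\dashrightarrow X_m
$$
over $Y$ with $K_{X_m}\sim_{\mathbb Q,Y}0$ and
$$
m\leq (2Id)^{c}.
$$
\end{thm}

Each step contracts a single extremal ray. The exponent depends neither on the Picard number nor on the number of components of the special fiber.

To treat all the pairs allowed in \cite[Theorem 1.3]{fujino}, we must also measure the boundary and the singularities.

\begin{defn}[Size]\label{size}
Let $(X,\Delta)$ be a $\mathbb Q$-factorial quasi-projective dlt pair of dimension $n\geq 2$, where $\Delta$ is a $\mathbb Q$-divisor. Let $f:X\to Y$ be a projective surjective morphism with connected fibers to a smooth curve, such that $K_X+\Delta$ is $\mathbb Q$-linearly trivial on a general fiber. Then $K_X+\Delta\sim_{\mathbb Q,Y}B$ for an effective vertical $\mathbb Q$-divisor $B$ whose support contains no fiber (see the proof of \cite[Theorem 1.3]{fujino}). Put $\Sigma=f(\Supp B)$. We choose
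\begin{itemize}
\item $f$-very ample Cartier divisors $A_1,\dots,A_\rho$ which span $N^1(X/Y)$, with sum $A$;
\item a projective resolution $p:W\to X$, with $g=f\circ p$, and a reduced simple normal crossing divisor $D$ on $W$ containing $\Exc(p)$, $\Supp p_*^{-1}\Delta$, and $g^{-1}(\Sigma)$;
\item a $g$-very ample divisor $G$ such that $G-p^*A$ is $g$-nef.
\end{itemize}
For a divisor $M$ on $W$ we put $\deg M=M\cdot G^{n-2}\cdot F$, where $F$ is a fiber of $g$. Let $d\geq 2$ be an integer. We say that these data have {\em{size}} $d$ if
\begin{itemize}
\item[(1)] $\deg G$, $\deg D$, $\#\Sigma$, and the coefficients of $p^*B$ are at most $d$,
\item[(2)] $dB$ is an integral divisor, and
\item[(3)] $X$ is $\frac1d$-lc and $dA+\Delta$ is $f$-nef.
\end{itemize}
These conditions hold for every sufficiently large and divisible $d$.
\end{defn}

For $h=(h_1,\dots,h_\rho)\in[1,2]^\rho$ we write $H_h=\sum_j h_jA_j$. Our main theorem is the following.

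\begin{thm}\label{main}
For every $n\geq 2$ there is a constant $c=c(n)$ with the following property. Consider data of dimension $n$ and size $d$, and let $0<\eta<1$. For every $h\in[1,2]^\rho$ outside a set of Lebesgue measure at most $\eta$, the $(K_X+\Delta)$-minimal model program over $Y$ with scaling of $H_h$
$$
(X,\Delta)=(X_0,\Delta_0)\dashrightarrow(X_1,\Delta_1)\dashrightarrow\cdots\dashrightarrow(X_m,\Delta_m)
$$
ends with $K_{X_m}+\Delta_m\sim_{\mathbb Q,Y}0$ after
$$
m\leq (d/\eta)^{c}
$$
steps. In particular, some minimal model program has at most $(2d)^c$ steps.
\end{thm}

\begin{rem}
The existence statement of \cite{fujino} has been widely generalized; see, for example, \cite{birkar} and \cite{hx}. The closest results on the number of steps are recent. Hashizume \cite[Theorem 1.1]{hashizume} bounds the lengths of all minimal model programs of a fixed klt pair with big boundary or of general type. Hu and Huang \cite[Corollary 1.2]{hh} do the same for a fixed lc pair and a fixed ample scaling divisor. These bounds are unspecified functions of the given pair. Explicit bounds in low dimensions are found in \cite{hlz}. We know of no earlier polynomial bound in arbitrary dimension.
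\end{rem}

\begin{rem}
No bound can grow more slowly than every power of $d$ (Example \ref{example}). We do not determine the best exponent, and we do not know whether the exceptional set of $h$ is needed. The termination of arbitrary sequences of flips is not proved here.
\end{rem}

Let us describe the proof and its sources. We bound Cartier indices by the local volume method of Han--Qi--Zhuang \cite{hqz}. As in \cite{hashizume}, this leaves finitely many possible walls in $N^1(X/Y)$, but a direct count of them is exponential in $\rho$. So we count valuations instead. Following Shokurov \cite{shokurov}, we detect each step by a valuation of small log discrepancy, which exists by a recent theorem of Landi \cite{landi}. There are infinitely many such valuations. The new point is that, near most scaling lines, they give only polynomially many asymptotic order functions. To prove this we stratify a jet scheme by means of multiplier ideals and apply B\'ezout's theorem. Multiplier ideals are used to approximate asymptotic orders along a minimal model program also in \cite{hw}. The random choice of $h$ is modeled on the isolation lemma \cite{mvv} and on the smoothed analysis of the simplex method \cite{st}.

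Section \ref{sec4} contains a second application of Theorem \ref{poly}, to varieties of general type.

\begin{notation}
The ground field is $\mathbb C$, and our terminology is that of \cite{km} and \cite{bchm}. The letter $c$ denotes a positive constant which depends only on the dimension and may change from line to line.

A {\em{valuation}} is $v=q\ord_E$, where $E$ is a prime divisor over $X$ and $q$ is a positive integer. Its {\em{log discrepancy}} $a_{X,\Delta}(v)$ is $q$ times that of $E$, and $a_X=a_{X,0}$. For an $\mathbb R$-Cartier divisor $M$, the number $v(M)$ is $q$ times the coefficient of $E$ in the pullback of $M$. We say that $v$ is {\em{over}} $P\in Y$ if its center on $Y$ is $P$. If $\Gamma\geq0$ is a divisor on a smooth variety $W$ and $y$ is a closed point of the center of $v$, then
\begin{equation}\label{izumi}
v(\Gamma)\leq \mult_y\Gamma\cdot a_W(v),
\end{equation}
because the log canonical threshold of $\Gamma$ at $y$ is at least $1/\mult_y\Gamma$.
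\end{notation}

\section{Polynomial termination lemma}\label{sec2}

In this section the general fiber need not be log Calabi--Yau.

\begin{say}[Setting]\label{setting}
Let $(X,\Delta)$ be a $\mathbb Q$-factorial dlt pair of dimension $n\geq2$, and let $f:X\to Y$ be a projective surjective morphism with connected fibers to a smooth quasi-projective curve. Suppose that $K_X+\Delta\equiv_YB$ for an effective $\mathbb Q$-divisor $B$. Fix a closed point $P\in Y$. We choose $A_j$, $A$, $p$, $g$, $D$, and $G$ as in Definition \ref{size}, with $\{P\}$ in place of $\Sigma$. Let $d\geq2$ be an integer such that
\begin{itemize}
\item[(a)] $\deg G$, $\deg D$, $\deg p^*B$, and the coefficients of $p^*B$ along the components of $g^{-1}(P)$ are at most $d$,
\item[(b)] $dB$ is numerically equivalent over $Y$ to an integral divisor, and
\item[(c)] $X$ is $\frac1d$-lc and $dA+\Delta$ is $f$-nef.
\end{itemize}
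Write $g^*P=\sum_jm_jF_j$ and $D=\sum_k D_k$. We have $\sum_jm_j\leq d$ and $\rho\leq\deg p^*A\leq d$. At most $2d$ of the $D_k$ meet $g^{-1}(P)$. Sections of line bundles are always taken over a small affine neighborhood of $P$.
\end{say}

\begin{say}[Scaling]\label{scaling}
Put $L(h,s)=H_h+sB$ for $h\in[1,2]^\rho$ and $s\geq0$. Let
$$
X=X_0\dashrightarrow X_1\dashrightarrow X_2\dashrightarrow\cdots
$$
be a $(K_X+\Delta)$-minimal model program over $Y$ with scaling of a large multiple of $H_h$ (see \cite[3.10]{bchm}). We use the reciprocals of the usual scaling numbers:
$$
s_i=\sup\{s\geq 0\mid \text{the pushforward of $L(h,s)$ to $X_i$ is nef over $Y$}\}.
$$
Then $s_{-1}:=0<s_0\leq s_1\leq\cdots$. If $s_i=\infty$, the program stops. Otherwise the $i$-th step contracts an extremal ray on which the pushforward of $B$ is negative and that of $L(h,s_i)$ is zero. We say that this step {\em{lies over}} $P$ if the exceptional locus of the contraction meets the fiber over $P$.
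\end{say}

\begin{thm}[Polynomial termination lemma]\label{poly}
In the setting of {\em{\ref{setting}}} and {\em{\ref{scaling}}}, let $T$ be a positive integer and let $0<\eta<1$. For every $h\in[1,2]^\rho$ outside a set of measure at most $\eta$, at most $(dT/\eta)^c$ steps with $s_i<T$ lie over $P$.
\end{thm}

For the rest of this section, a number is called {\em{moderate}} if it is at most $(dT/\eta)^c$. We put $\Omega=[1,2]^\rho\times[0,T]$. A linear form in $(h,s)$ has {\em{height}} at most $M$ if its coefficients can be written with a common denominator at most $M$ and with numerators of absolute value at most $M$.

Besides the standard theorems of the minimal model program and of multiplier ideals, we use the following three results.

\begin{thm}\label{inputs}
Let $V$ be a klt variety of dimension $n$.
\begin{itemize}
\item[(1)] {\em{(Landi \cite{landi}.)}} The minimal log discrepancy is lower semicontinuous on the closed points of $V$. In particular, every closed point is the center of a prime divisor $E$ over $V$ with $a_V(\ord_E)\leq n$.
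\item[(2)] {\em{(Xu--Zhuang \cite[Corollary 1.4]{xz}.)}} At a closed point $x$, the Cartier index of any $\mathbb Q$-Cartier integral divisor is at most $n^n/\widehat{\vol}(x,V)$. Here $\widehat{\vol}(x,V)$ is the infimum of $a_V(v)^n\vol(v)$ over the valuations $v$ with center $x$; divisorial valuations suffice by \cite{lx}.
\item[(3)] {\em{(Ein--Lazarsfeld--Musta\c t\u a \cite[\S2]{elm}.)}} Let $V$ be smooth. Every valuation $v$ with a center on $V$ is the order along the generic arc of an irreducible cylinder of codimension $a_V(v)$ in the arc space. Conversely, the generic arc of an irreducible cylinder $C$ which does not dominate $V$ defines a valuation $w$, and $a_V(w)\leq\operatorname{codim}C$.
\end{itemize}
\end{thm}

Only the last sentence of (1) is used. Any bound depending only on $n$ would serve equally well there.

We begin with two numerical estimates. The first is an effective form of Zariski's lemma.

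\begin{lem}\label{zariski}
Let $N$ be a $g$-nef $\mathbb R$-divisor and let $V=\sum_ju_jm_jF_j$ with $u_j\in\mathbb R$. If $(N+V)\cdot F_j\cdot G^{n-2}\geq0$ for every $j$, then
$$
\max_j u_j-\min_j u_j\leq \deg G\cdot\deg N.
$$
\end{lem}

\begin{proof}
Let $u'<u''$ be consecutive values among the $u_j$, and put $J=\{j\mid u_j\geq u''\}$. Multiply the $j$-th inequality by $m_j$ and sum over $J$. Since $g^*P\cdot F_j\equiv0$, we get
$$
\sum_{j\in J,\,k\notin J}(u_j-u_k)\,m_jm_k\,F_j\cdot F_k\cdot G^{n-2}\leq\deg N.
$$
The fiber is connected, so the left side is at least $u''-u'$. There are at most $\deg G$ components, and the lemma follows.
\end{proof}

For an $\mathbb R$-divisor $M$ on $W$, let $\|M\|$ be the least $a\geq0$ such that $aG+M$ and $aG-M$ are nef on every $F_j$. This is a seminorm, and $\|p^*A_j\|\leq1$.

\begin{lem}\label{norm}
The numbers $\|D_k\|$, $\|K_W\|$, and $\|p^*B\|$ are at most $d^c$. If $\Gamma\geq0$ is a $\mathbb Q$-divisor on $W$ and $b\geq n+\|K_W+\Gamma\|$ is an integer, then $\mathcal O_W(bG)\otimes\mathcal J(\Gamma)$ is generated by sections near $g^{-1}(P)$.
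\end{lem}

\begin{proof}
Each $F_j$ is smooth and is embedded by $G$ with degree at most $d$. Let $R$ be an effective divisor of degree $e$ on $F_j$. The cones over $R$ with general linear vertices show that $|eG-R|$ is free. A member $R'$ of this system has degree at most $ed$, so $edG-R'$ is nef. Hence $edG\pm R$ are both nef on $F_j$. By linearity the same holds for effective $\mathbb Q$-divisors $R$.

A horizontal effective divisor $M$ restricts to an effective divisor of degree at most $\deg M$ on $F_j$. For $k\ne j$, the divisor $F_k|_{F_j}$ has degree at most $d^2$ by B\'ezout's theorem, and $m_jF_j|_{F_j}\equiv-\sum_{k\neq j}m_kF_k|_{F_j}$. Finally, $K_{F_j}+nG$ is linearly equivalent to the ramification divisor of a general projection to $\mathbb P^{n-1}$. Its degree is at most $d^2$, since a curve section has genus at most $(d-1)(d-2)/2$. Together with adjunction, this proves the first assertion.

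For $1\leq i\leq n-1$, the divisor $(b-i)G-K_W-\Gamma$ is ample over a neighborhood of $P$. The fibers have dimension $n-1$. So the second assertion follows from relative Nadel vanishing and Castelnuovo--Mumford regularity (see \cite[\S1.8, \S9.4]{laz}).
\end{proof}

\begin{say}[Models and asymptotic orders]\label{models}
Let $\varphi:X\dashrightarrow X'$ be a birational contraction over $Y$, where $X'$ is $\mathbb Q$-factorial, klt, and projective over $Y$. For a valuation $v$, put
$$
\ell^v_{X'}(M)=v(M)-v(\varphi_*M).
$$
By the negativity lemma, this depends only on the class of $M$ in $N^1(X/Y)$, and it is nonpositive if $M$ is $f$-nef. It is at most $v(M)$ if $M\geq0$. Moreover,
$$
\ell^v_{X'}(B)=a_{X',\varphi_*\Delta}(v)-a_{X,\Delta}(v).
$$
We regard $\ell^v_{X'}(h,s)=\ell^v_{X'}(L(h,s))$ as a linear form in $(h,s)$.

For $s>0$, we call $X'$ a {\em{model at}} $(h,s)$ if $\varphi_*L(h,s)$ is nef over $Y$ and $\ell^v_{X'}(h,s)\geq0$ for all $v$. Such models exist by \cite{bchm}, applied to $K_X+\Delta+\frac1sH_h$. The model at $(h,0)$ is $X$. In \ref{scaling}, $X_i$ is a model at $(h,s)$ whenever $s_{i-1}\leq s\leq s_i$.

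The asymptotic order
$$
\sigma_v(h,s)=\inf\{v(\Gamma)\mid 0\leq\Gamma\equiv_YL(h,s)\}
$$
is a convex function, and $0\leq\sigma_v(h,s)\leq s\,v(B)$. Clearly $\ell^v_{X'}\leq\sigma_v$. Let $X'$ be a model at $(h,s)$. Then every effective $\Gamma'\equiv_Y\varphi_*L(h,s)$ is the pushforward of an effective $\Gamma\equiv_YL(h,s)$, and $v(\Gamma)=v(\Gamma')+\ell^v_{X'}(h,s)$. Since $\varphi_*L(h,s)$ is nef and big over $Y$, we obtain
\begin{equation}\label{sigma}
\sigma_v(h,s)=\ell^v_{X'}(h,s).
\end{equation}
We also see that the infimum can be approached for finitely many $v$ at once, and by $\mathbb Q$-divisors if $(h,s)$ is rational.
\end{say}

\begin{lem}\label{estimates}
Let $X'$ be a model at a point of $\Omega$, and put $\kappa=(n+1)d^2T$. Then every valuation $v$ over $P$ satisfies $a_{W,D}(v)\leq a_{X'}(v)$ and
\begin{equation}\label{tame}
a_W(v)\leq\kappa\, a_{X'}(v),\qquad
|\ell^v_{X'}(A_j)|,\ |\ell^v_{X'}(B)|\leq\kappa\, a_W(v).
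\end{equation}
\end{lem}

\begin{proof}
Write $\ell=\ell^v_{X'}$ and $\Delta'=\varphi_*\Delta$. We have $\ell(A_j)\leq0$ and $\ell(h,s)\geq0$. Therefore $\ell(B)\geq 0$ and
$$
0\leq-\ell(A_j)\leq-\ell(A)\leq T\ell(B)\leq Tv(B).
$$
By (a), the multiplicity of $p^*B$ at a point of $g^{-1}(P)$ is at most $(n+1)d$. So \eqref{izumi} gives the bounds for $\ell$. Next,
$$
a_{X'}(v)=a_{X,\Delta}(v)+\ell(B)+v(\Delta')\geq a_{X,\Delta}(v)\geq a_{W,D}(v).
$$
Put $\theta=1/(dT)$. By (c), $\ell(\Delta)\leq-d\ell(A)\leq\ell(B)/\theta$. Hence
$$
v(\Delta')\geq\theta v(\Delta')=\theta(v(\Delta)-\ell(\Delta))\geq\theta v(\Delta)-\ell(B),
$$
and so $a_{X'}(v)\geq a_{X,\Delta}(v)+\theta v(\Delta)\geq\theta a_X(v)$. Finally, (c) gives
$$
a_X(v)\geq a_W(v)-(1-\tfrac1d)v(D)\geq\tfrac1d a_W(v).\qedhere
$$
\end{proof}

\begin{lem}\label{height}
Let $X\dashrightarrow X'$ be as in {\em{\ref{models}}}. Suppose that \eqref{tame} holds for all $v$ over $P$, with some $\kappa\geq d$. Then $\ell^v_{X'}$ has height at most $\kappa^ca_W(v)$ for every $v$ over $P$.
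\end{lem}

\begin{proof}
Let $t$ be a local parameter at $P$. Choose sections $z_0,\dots,z_{n-1}$ of $A_1$ which are algebraically independent on one component of $f^{-1}(P)$. Let $R_k$ be the space of polynomials $\Phi(t,z)$ which are homogeneous of degree $k$ in $z$ and of degree less than $k$ in $t$. It is a space of sections of $kA_1$ of dimension at least $k^n/(n-1)!$.

Write a nonzero $\Phi\in R_k$ as $t^j\Phi_0$ with $\Phi_0(0,z)\ne0$. Near $g^{-1}(P)$ we have $p^*\ddiv\Phi_0=\Gamma+V$, where $\Gamma\geq0$ is horizontal and $V\geq0$ is supported on a proper subset of $g^{-1}(P)$. Lemma \ref{zariski}, applied to $kp^*A_1$ and $-V$, gives $V\leq kd^2g^*P$. Since $\deg\Gamma\leq kd$, the multiplicity of $p^*\ddiv\Phi$ is at most $3kd^3$ at every point of $g^{-1}(P)$.

Let $v$ be centered at a closed point $x\in X'$ over $P$. By \eqref{izumi} and \eqref{tame},
$$
v(\varphi_*\ddiv\Phi)=v(\ddiv\Phi)-k\ell^v_{X'}(A_1)\leq k\beta a_{X'}(v),\qquad\beta=(3d^3+\kappa)\kappa.
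$$
If $k\varphi_*A_1$ is Cartier, it follows that $R_k$ injects into the quotient of $\mathcal O_{X',x}$ by the ideal of functions of order greater than $k\beta a_{X'}(v)$. Hence $a_{X'}(v)^n\vol(v)\geq\beta^{-n}$.

By Theorem \ref{inputs} (2), every element of the class group of $\mathcal O_{X',x}$ has order at most $r=(n\beta)^n$. In a finite abelian group the exponent is the order of some element. So any finite set of integral divisors has a common Cartier index at most $r$ at $x$. The same holds on $X$, since $X$ itself satisfies \eqref{tame}. By (b), for every $v$ over $P$ the coefficients of $\ell^v_{X'}$ have a common denominator at most $dr^2$. Their absolute values are bounded by \eqref{tame}.
\end{proof}

In the rest of this section $\kappa=(n+1)d^2T$. The last two lemmas and \eqref{sigma} give the following statement.

\begin{lem}\label{pl}
Let $v$ be over $P$ with $a_W(v)$ moderate. Then, on $\Omega$, the function $\sigma_v$ is the maximum of finitely many linear forms of moderate height.
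\end{lem}

The next lemma compares two asymptotic orders by means of a single section of moderate degree.

\begin{lem}\label{test}
Fix a moderate number $a$. Let $w$ be over $P$ with $a_W(w)\leq a$, and let $\lambda\in\Omega$ be a rational point whose coordinates have a moderate common denominator. Then there is a nonzero section $u$ of $bG$, with $b$ and $w(u)$ moderate, such that
$$
v(u)=w(u)\quad\Longrightarrow\quad\sigma_v(\lambda)\leq\sigma_w(\lambda)
$$
for every $v$ over $P$ with $a_W(v)\leq a$.
\end{lem}

\begin{proof}
By Lemma \ref{pl}, the numbers $\sigma_v(\lambda)$ with $a_W(v)\leq a$ have moderate denominators. So there is a moderate integer $k$ such that any two distinct ones differ by more than $(a+1)/k$.

Choose an effective $\mathbb Q$-divisor $\Gamma\equiv_YL(\lambda)$ with $w(\Gamma)\leq\sigma_w(\lambda)+1/k$, and put $\mathfrak j=\mathcal J(W,kp^*\Gamma)$. Subadditivity \cite[Theorem 9.5.20]{laz} gives $\mathcal O_W(-ekp^*\Gamma)\subset\mathfrak j^e$ for sufficiently divisible $e$. Hence
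$$
w(\mathfrak j)\leq kw(\Gamma)\leq k\sigma_w(\lambda)+1,
$$
which is moderate. By Lemma \ref{norm}, there are a moderate $b$ and a section $u$ of $\mathcal O_W(bG)\otimes\mathfrak j$ with $w(u)=w(\mathfrak j)$. If $v(u)=w(u)$, then the definition of the multiplier ideal gives
$$
k\sigma_v(\lambda)-a\leq kv(\Gamma)-a_W(v)<v(u)\leq k\sigma_w(\lambda)+1.
$$
By the choice of $k$, this implies $\sigma_v(\lambda)\leq\sigma_w(\lambda)$.
\end{proof}

A function as in Lemma \ref{pl} may have exponentially many linear pieces. Near most lines $\{h\}\times[0,T]$, however, it is controlled by a few test points. We call a cube in $[1,2]^\rho$ with edges parallel to the axes a {\em{moderate cube}} if it has side $1/q$ and vertices in $\frac1q\mathbb Z^\rho$ for a moderate integer $q$.

\begin{lem}\label{convex}
Let $Q$ be a moderate cube. Let $\Psi$ be a set of moderately many functions, each a maximum of linear forms of moderate height. Then $Q$ can be cut into equal moderate cubes $Q'$ such that all but a proportion $\eta/(n+1)$ of them have the following property.

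For each $\psi\in\Psi$ there is a set $\Lambda_\psi\subset Q\times[0,T]$ of moderately many rational points, each with a moderate common denominator, such that every convex function $\psi'\geq\psi$ on $Q\times[0,T]$ which equals $\psi$ on $\Lambda_\psi$ equals $\psi$ on $Q'\times[0,T]$.
\end{lem}

\begin{proof}
A cube $Q'$ with lowest corner $h^0$ and side $\varepsilon$ lies in the simplex $\widehat{Q'}$ with vertices $h^0$ and $h^0+\rho\varepsilon e_j$, where $e_1,\dots,e_\rho$ is the standard basis. We first prove an auxiliary statement.

\begin{itemize}
\item[$(*)$] Consider $k$ convex piecewise affine functions on $\mathbb R^\rho$, each with at most $\nu$ breakpoints on every line parallel to an axis. Cut a cube into $N^\rho$ equal cubes $Q'$. Then, for all but a proportion $4k\nu\rho^2/N$ of them, all the functions are affine on $\widehat{Q'}$.
\end{itemize}
Let $\varepsilon$ be the side of the small cubes. Call $h$ good if all the functions are affine on all the segments $h+[-2\rho\varepsilon,2\rho\varepsilon]e_j$. By Fubini's theorem, the other points fill a proportion at most $4k\nu\rho^2/N$ of the big cube. At a good point, a supporting affine function agrees with the given function on the segments, and hence on their convex hull. If $h\in Q'$, this convex hull contains $\widehat{Q'}$. This proves $(*)$.

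Let $M$ bound the heights. A coefficient of one of our linear forms takes at most $3M^2$ values. Grouping the forms by the coefficient of $s$, we write
$$
\psi(h,s)=\max_b\,(\psi_b(h)+bs).
$$
There are at most $3M^2$ values of $b$, and each $\psi_b$ has at most $3M^2$ breakpoints on a line parallel to an axis. By $(*)$, we can cut $Q$ into moderate cubes $Q^1$ such that, after discarding a proportion $\eta/(2n+2)$ of them, every $\psi_b$ is a single linear form on $Q^1$.

Fix such a $Q^1$. For each $\psi$, consider the affine functions $\tau$ of $h$ given by
$$
0,\qquad T,\qquad(\psi_b-\psi_{b'})/(b'-b)\quad(b\ne b').
$$
Apply $(*)$ in $Q^1$ to the absolute values of their differences and of the equations of the facets of $Q^1$. After discarding a further proportion $\eta/(2n+2)$, we obtain moderate cubes $Q'$ such that $\widehat{Q'}\subset Q^1$ and, for each $\psi$, the functions $\tau$ are totally ordered on $\widehat{Q'}$.

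The graphs of those $\tau$ with $0\leq\tau\leq T$ cut $\widehat{Q'}\times[0,T]$ into polytopes on which $\psi$ is linear. Let $\Lambda_\psi$ consist of the points $(h,\tau(h))$ for these $\tau$ and the $\rho+1$ vertices $h$ of $\widehat{Q'}$. Their number and their denominators are moderate. Each polytope is the convex hull of a subset of $\Lambda_\psi$. On it, $\psi'-\psi$ is convex and nonnegative, so it vanishes.
\end{proof}

\begin{say}[Small valuations and jets]\label{jets}
A valuation $v$ over $P$ is {\em{small}} if
$$
a_{W,D}(v)\leq n\quad\text{and}\quad a_W(v)\leq n\kappa.
$$
We construct moderately many spaces of jets in which all small valuations have codimension at most $n$.

Let $S$ be an irreducible component of an intersection of components of $D$, at least one of which lies in $g^{-1}(P)$. Number these components $D_1,\dots,D_r$. Let $S^\circ$ be the complement in $S$ of the other components of $D$. By Lemma \ref{norm}, the number of such $S$ and their $G$-degrees are at most $d^c$.

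Let $y\in S^\circ$ be a closed point. Since $\mathcal J(D_i)=\mathcal O_W(-D_i)$, Lemma \ref{norm} provides an integer $b_0\leq d^c$, a section $u_0$ of $G$ with $u_0(y)\ne0$, and sections $u_1,\dots,u_n$ of $b_0G$ with the following properties. The functions $x_i=u_i/u_0^{b_0}$ are \'etale coordinates at $y$. For $i\leq r$, the divisor $\ddiv u_i-D_i$ is effective and misses $y$. We can write
$$
\ddiv(dx_1\wedge\cdots\wedge dx_n)=\Theta-(n+1)b_0\ddiv u_0,\qquad\Theta\geq0.
$$
Put
$$
\Pi=\ddiv u_0+\Theta+\sum_{i\leq r}(\ddiv u_i-D_i)+\sum_{k>r}D_k.
$$
Then $y\notin\Supp\Pi$ and $\|\Pi\|\leq d^c$. We call the complement $U$ of $\Supp\Pi$ a {\em{chart}}. If an irreducible closed subset $V\subset S$ meets $U$, then $V\setminus U$ has smaller dimension, and its components have total degree at most $\|\Pi\|$ times the degree of $V$. By induction on the dimension, $S^\circ$ is covered by at most $d^c$ charts. We fix such a cover.

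The derivative $\partial\phi/\partial x_i$ of a rational function $\phi$ is, up to sign, the quotient of $d\phi\wedge\bigwedge_{l\neq i}dx_l$ by $dx_1\wedge\cdots\wedge dx_n$. The poles of $\bigwedge_{l\ne i}dx_l$ are bounded by $nb_0\ddiv u_0$. Therefore, for an integer $e\geq 0$,
\begin{equation}\label{poles}
\phi\in H^0(e\Pi)\quad\Longrightarrow\quad\partial\phi/\partial x_i\in H^0((e+2)\Pi).
\end{equation}

Fix an integer $K\geq n\kappa$. {\em{None of the bounds below depends on $K$.}} A $K$-jet in $U$ is given by its origin $y$ and by expansions
$$
x_i=x_i(y)+\xi_{i1}z+\cdots+\xi_{iK}z^K.
$$
Given integers $1\leq\mu_1,\dots,\mu_r\leq n\kappa$, let $\mathcal Y=\mathcal Y(S,U,\mu)$ be the space of $K$-jets with origin in $S\cap U$ along which $x_i$ has order exactly $\mu_i$ for $i\leq r$. There are moderately many such spaces. Each has codimension $\sum\mu_i$ in the $K$-jet scheme of $W$. The coordinates $\xi_{il}$ which are not forced to vanish identify it with an open subset of $S\times\mathbb P^N$ for some $N$.

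Let $\zeta$ be the hyperplane class of $\mathbb P^N$. For an irreducible closed subset $Z\subset\mathcal Y$, put
$$
\delta(Z)=\sum_{j=0}^{\dim Z}G^j\cdot\zeta^{\dim Z-j}\cdot\overline Z.
$$
This is a positive integer, and $\delta(\mathcal Y)$ is the degree of $S$. By Theorem \ref{inputs} (3), the cylinder over $Z$ defines a valuation $w_Z$ over $P$, and
\begin{equation}\label{wz}
a_W(w_Z)\leq n^2\kappa+\operatorname{codim}_{\mathcal Y}Z.
\end{equation}

Now let $v$ be small. Then $v(D)\leq a_W(v)\leq n\kappa$. So the $K$-jet of the generic arc given by Theorem \ref{inputs} (3) lies in some $\mathcal Y$, with $\mu_i=v(D_i)$. We fix one such $\mathcal Y$ and denote the closure of this jet by $C_v\subset\mathcal Y$. We have
\begin{equation}\label{codim}
\operatorname{codim}_{\mathcal Y}C_v\leq a_W(v)-v(D)=a_{W,D}(v)\leq n.
\end{equation}
If $C_v\subset Z$, then $v(\Gamma)\geq w_Z(\Gamma)$ for every $\Gamma\geq0$, by semicontinuity of the order along arcs. Thus
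\begin{equation}\label{special}
C_v\subset Z\quad\Longrightarrow\quad\sigma_v\geq\sigma_{w_Z}.
\end{equation}
\end{say}

\begin{lem}\label{cut}
Let $Z\subset\mathcal Y$ be irreducible and closed, and let $u$ be a nonzero section of $bG$ with $e=w_Z(u)\leq K$. Then there are irreducible closed subsets $Z_1,\dots,Z_k$ of codimension one in $Z$, possibly none, such that
$$
\sum_i\delta(Z_i)\leq\bigl((b+2e)\|\Pi\|+e\bigr)\,\delta(Z),
$$
and such that $v(u)=e$ for every small $v$ for which $C_v$ lies in $Z$ but in no $Z_i$.
\end{lem}

\begin{proof}
Put $\phi=u/u_0^b$. Let $\Phi$ be the function on $\mathcal Y$ given by the coefficient of $z^e$ in the expansion of $\phi$ along a jet. The lower coefficients vanish on $Z$, and $\Phi$ does not vanish identically on $Z$. Let the $Z_i$ be the components of $Z\cap\{\Phi=0\}$. The last assertion is then clear.

By Taylor's formula, $\Phi$ is a polynomial of degree at most $e$ in the $\xi_{il}$. Its coefficients are linear combinations of derivatives of $\phi$ of order at most $e$, restricted to $S$. By \eqref{poles}, $\Phi$ extends to a section of $(b+2e)\Pi|_S+e\zeta$ on $S\times\mathbb P^N$. Intersect its divisor with $\overline Z$. The inequality follows because $G$, $\zeta$, and $\|\Pi\|G-\Pi$ are nef on $S\times\mathbb P^N$.
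\end{proof}

\begin{proof}[Proof of {\em{Theorem \ref{poly}}}]
We divide the proof into three steps.

\begin{step}\label{step1}
We construct moderate cubes
$$
[1,2]^\rho=Q_0\supset Q_1\supset\cdots\supset Q_{n+1}
$$
and finite sets $\mathcal Z_0,\dots,\mathcal Z_{n+1}$ with the following properties.
\begin{itemize}
\item[(i)] Each $Z\in\mathcal Z_k$ is irreducible and closed of codimension $k$ in some $\mathcal Y$, and $\sum_{Z\in\mathcal Z_k}\delta(Z)$ is moderate.
\item[(ii)] For every small $v$, either $C_v\subset Z$ for some $Z\in\mathcal Z_k$, or $\sigma_v=\sigma_{w_Z}$ on $Q_k\times[0,T]$ for some $Z\in\mathcal Z_0\cup\cdots\cup\mathcal Z_{k-1}$.
\end{itemize}
Let $\mathcal Z_0$ be the set of all the spaces $\mathcal Y$. Suppose that $Q_k$ and $\mathcal Z_k$ are given, with $k\leq n$. By (i), \eqref{wz}, and Lemma \ref{pl}, we can apply Lemma \ref{convex} to $Q_k$ and the functions $\sigma_{w_Z}$ with $Z\in\mathcal Z_k$. Let $Q_{k+1}$ be any of the subcubes having the property stated there, and let $\Lambda_Z$ be the corresponding test sets.

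For $Z\in\mathcal Z_k$ and $\lambda\in\Lambda_Z$, apply Lemma \ref{test} to $w_Z$ and $\lambda$, with $a=n^2\kappa+n$. Then apply Lemma \ref{cut} to the resulting section $u$. Let $\mathcal Z_{k+1}$ consist of all the subsets so obtained. It satisfies (i). The moderate bounds for $w_Z(u)$ in the $n+1$ rounds do not depend on $K$, so we may fix $K$ larger than all of them in advance.

To check (ii), suppose that $C_v$ lies in some $Z\in\mathcal Z_k$ but in no member of $\mathcal Z_{k+1}$. Then $\sigma_v\leq\sigma_{w_Z}$ on $\Lambda_Z$ by Lemmas \ref{cut} and \ref{test}. The opposite inequality holds everywhere by \eqref{special}. So Lemma \ref{convex} gives $\sigma_v=\sigma_{w_Z}$ on $Q_{k+1}\times[0,T]$.

There are only $n+1$ rounds, so all the exponents depend only on $n$. In each round we discard a proportion at most $\eta/(n+1)$ of each cube. Hence the possible cubes $Q_{n+1}$ cover a set of measure at least $1-\eta$.

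By \eqref{codim}, the first alternative in (ii) is impossible for $k=n+1$. Thus, for $h\in Q_{n+1}$, the small valuations give only moderately many functions $\sigma_v(h,\cdot)$ on $[0,T]$. Each is convex with moderately many slopes. Consequently, the set
$$
\mathcal B_h=\{s\in(0,T)\mid\text{$s$ is a breakpoint of $\sigma_v(h,\cdot)$ for some small $v$}\}
$$
has moderately many elements.
\end{step}

\begin{step}\label{step2}
Removing a set of measure zero, we may assume that $h_1,\dots,h_\rho$ are linearly independent over $\mathbb Q$. We claim that $s_i<s_{i+1}$ whenever $s_i<\infty$.

Let $X_i\to T_i$ be the $i$-th extremal contraction, and let $\gamma_i$ be a contracted curve. For a divisor $M$ on $X$ with pushforward $M_i$ on $X_i$, put
$$
\chi_i(M)=-(M_i\cdot\gamma_i)/(B_i\cdot\gamma_i).
$$
This is a rational linear form on $N^1(X/Y)$, and $s_i=\sum_jh_j\chi_i(A_j)$. If $s_i=s_{i+1}$, then $\chi_i(A_j)=\chi_{i+1}(A_j)$ for all $j$, so $\chi_i=\chi_{i+1}$. Apply this to the strict transform of the pullback of a divisor on $T_i$ which is ample over $Y$. We find that $X_{i+1}\to T_i$ contracts $\gamma_{i+1}$. This is impossible, because $B_{i+1}$ is ample over $T_i$ and negative on $\gamma_{i+1}$.
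\end{step}

\begin{step}\label{step3}
Suppose that the $i$-th step lies over $P$ and that $s_i<T$. Take a closed point over $P$ in the exceptional locus of $X_i\to T_i$. By Theorem \ref{inputs} (1), it is the center of a valuation $v$ with $a_{X_i}(v)\leq n$. By Lemma \ref{estimates}, $v$ is small. Its log discrepancy increases strictly at this step \cite[Lemma 3.38]{km}, that is,
$$
\ell^v_{X_i}(B)<\ell^v_{X_{i+1}}(B).
$$
By \eqref{sigma}, these two numbers are the slopes of $\sigma_v(h,\cdot)$ on $(s_{i-1},s_i)$ and on $(s_i,s_{i+1})$. Both intervals are nonempty by Step \ref{step2}. So $s_i\in\mathcal B_h$. The $s_i$ are distinct, and the theorem follows from Step \ref{step1}.\qedhere
\end{step}
\end{proof}

\section{Proofs}\label{sec3}

It remains to bound the numbers $s_i$ for a degeneration of log Calabi--Yau pairs.

\begin{proof}[Proof of {\em{Theorem \ref{main}}}]
Since $B$ is vertical, $\deg p^*B=0$. So the conditions of \ref{setting} hold for every $P\in\Sigma$. We claim that
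\begin{equation}\label{width}
B_i\ne0\quad\Longrightarrow\quad s_i\leq2d^4,
\end{equation}
where $B_i$ is the pushforward of $B$ to $X_i$.

Take a component of $B$ which survives on $X_i$. Let $P$ be its image in $Y$, and let $F_1$ be its strict transform on $W$. Let $F_2$ be the strict transform of a component of $f^{-1}(P)$ which is not contained in $\Supp B$. For a real number $s$ with $s_{i-1}\leq s\leq s_i$, put
$$
V=\sum_j\bigl(s\ord_{F_j}(B)-\sigma_{\ord_{F_j}}(h,s)\bigr)F_j=\sum_ju_jm_jF_j.
$$
Let $\Gamma\equiv_YL(h,s)$ be effective. Then $p^*\Gamma-\sum_j\ord_{F_j}(\Gamma)F_j$ is effective and contains no $F_j$. Letting all the $\ord_{F_j}(\Gamma)$ tend to their infima as in \ref{models}, we get
$$
(p^*H_h+V)\cdot F_j\cdot G^{n-2}\geq0\quad\text{for every $j$}.
$$
As $F_1$ is a divisor on both $X$ and $X_i$, \eqref{sigma} gives $\sigma_{\ord_{F_1}}(h,s)=0$. We have $\ord_{F_1}(B)\geq1/d$ and $m_1\leq d$, so $u_1\geq s/d^2$. On the other hand, $u_2\leq0$. Since $\deg p^*H_h\leq2d$, Lemma \ref{zariski} yields $s/d^2\leq2d^2$. This proves \eqref{width}.

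In particular, the program stops at $X_i$ if and only if $B_i=0$. Every contracted curve lies in $\Supp B_i$, so every step lies over a point of $\Sigma$. Apply Theorem \ref{poly} at each point of $\Sigma$, with $T=3d^4$ and with $\eta/d$ in place of $\eta$. For $h$ outside a set of measure at most $\eta$, the total number of steps is at most $d(3d^6/\eta)^c$. After enlarging $c$, this is at most $(d/\eta)^c$. On the last model, $K_{X_m}+\Delta_m\sim_{\mathbb Q,Y}B_m=0$.
\end{proof}

\begin{proof}[Proof of {\em{Theorem \ref{semi}}}]
We take $\Delta=0$, $W=X$, $G=A$, and $D=\Supp f^*P$. Then $\deg G=d$, $\deg D=0$, and $\Sigma\subset\{P\}$.

The divisor $IK_X$ is linearly equivalent over $Y$ to an integral divisor $\sum b_jF_j$ supported on $D$. Choose $k$ with $b_k/m_k$ minimal. Then
$$
IB=\sum_j b_jF_j-(b_k/m_k)f^*P,
$$
so $Im_kB$ is integral. The divisor $K_X+nA$ is $f$-free by relative Kodaira vanishing and Castelnuovo--Mumford regularity. It has degree $nd$, and $K_X+nA-B\equiv_YnA$. Lemma \ref{zariski} therefore gives $B\leq nd^2f^*P$. So the coefficients of $B$ are at most $nd^3$.

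It follows that our data have size $2nIm_kd^3\leq2nId^4$. Now we apply Theorem \ref{main} with $\eta=1/2$.
\end{proof}

\begin{ex}\label{example}
Let $V$ be an abelian variety of dimension $n-1$ and Picard number one, with a very ample divisor $M$. Let $X$ be the blow-up of $V\times\mathbb A^1$ at $k$ points of $V\times\{0\}$, with exceptional divisors $E_1,\dots,E_k$. Then $X\to\mathbb A^1$ is semi-stable. Denote the pullback of $M$ again by $M$. The divisors
$$
A_0=\sum_{i=1}^k(2M-E_i),\qquad A_j=A_0+M-E_j\quad(1\leq j\leq k)
$$
are relatively very ample and span $N^1(X/\mathbb A^1)$. They give
$$
d=(2k^2+3k)^{n-1}M^{n-1}.
$$
Every minimal model program must contract all the $E_i$, so it has at least $k$ steps. Hence $c(n)\geq1/(2n-2)$ in Theorem \ref{semi}.
\end{ex}

\section{Varieties of general type}\label{sec4}

Theorem \ref{poly} also gives a quantitative form of the existence of minimal models for varieties of general type \cite{bchm}.

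\begin{thm}\label{general}
For every $n\geq2$ there is a constant $c=c(n)$ with the following property. Let $V$ be a smooth projective $n$-fold of general type. Let $A_1,\dots,A_\rho$ be very ample divisors which span $N^1(V)$, let $A$ be their sum, and put $d=A^n$. Then some sequence of at most $d^c$ flips and divisorial contractions leads from $V$ to a minimal model.
\end{thm}

\begin{proof}
Note that $d\geq 2$. As in the proof of Lemma \ref{norm}, $K_V\cdot A^{n-1}\leq d^2$ and $|d^2A-K_V|$ is free. Restricting sections successively to a smooth member of $|A|$, we get
$$
\vol(K_V-\varepsilon A)\geq\vol(K_V)-n\varepsilon d^{2n-1}.
$$
By \cite{hm} and \cite{takayama}, $\vol(K_V)$ has a positive lower bound which depends only on $n$. So there is a rational number $\varepsilon$ with $d^{-c}\leq\varepsilon\leq1$ such that
$$
K_V\equiv B=\varepsilon A'+B',\qquad A'\in|A|,\quad B'\geq0.
$$

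Put $X=W=V\times\mathbb A^1$, $Y=\mathbb A^1$, $P=0$, $\Delta=0$, $D=V\times\{0\}$, and $G=A$, where divisors on $V$ are identified with their pullbacks. The conditions of \ref{setting} hold with $d^2$ in place of $d$. The product with $\mathbb A^1$ of a $K_V$-minimal model program with scaling of $H_h$ is a program as in \ref{scaling}, and all its steps lie over $P$.

Let $v$ be over $P$ and write $\ell=\ell^v_{X_i}$. We have $a_W(v)\leq a_{X_i}(v)$. By \eqref{izumi},
$$
0\leq\ell(B)\leq v(B)\leq d^2a_W(v)
$$
and
$$
0\leq-\varepsilon\ell(A_j)\leq-\varepsilon\ell(A)=\ell(B')-\ell(B)\leq v(B')\leq d^2a_W(v).
$$
Thus every $X_i$ satisfies \eqref{tame} with $\kappa=d^2/\varepsilon$.

For the $i$-th step, Theorem \ref{inputs} (1) gives a valuation $v$ over $P$ which is centered in the exceptional locus and satisfies $a_W(v)\leq a_{X_i}(v)\leq n+1$. By Lemma \ref{height}, the forms $\ell^v_{X_i}$ and $\ell^v_{X_{i+1}}$ have height at most $M=d^c$. They agree at $(h,s_i)$ by \eqref{sigma}, and their coefficients of $s$ are different. Hence $s_i\leq4\rho M^3\leq4dM^3$. We conclude by applying Theorem \ref{poly} with $\eta=1/2$ and $T=\lfloor4dM^3\rfloor+1$.
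\end{proof}

\end{document}
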